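\documentclass{physeauth}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\begin{frontmatter}

\title{Bounds on diffusion at all length scales in the Anderson model at high temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study density waves in the $3$D Anderson model at infinite temperature and ask how closely they can follow the diffusion equation. Our bounds are rigorous and hold at every wavelength, for all times and for every strength of disorder. For Gaussian on-site energies the mean square displacement is at most $C t \exp(C\sqrt{\log t})$ at large $t$, so that no superdiffusive power law can persist. For smooth distributions with stretched exponential or power law tails it is at most $Ct$. For Cauchy disorder we also examine the range of wavelengths in which the waves relax exponentially at the rate given by second order projection operator theory. At an accuracy of $1/2000$ this range is empty, however the disorder is tuned.
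\end{abstract}

\end{frontmatter}

The standard description of a quantum particle in a disordered solid goes back to Anderson \cite{anderson}. In the one-particle subspace its Hamiltonian reads
\begin{equation}
H = T + \sum_x \epsilon_x \, |x\rangle\langle x| \; ,
\end{equation}
where $T$ is a real hopping matrix between nearest neighbors $x \sim y$ of a cubic lattice. The $\epsilon_x$ are independent random numbers with a common density $p$, and $\E$ denotes the average over them.

Steinigeweg and Gemmer \cite{sg} asked on which length scales this model obeys a diffusion equation at infinite temperature. They obtained a diffusion constant from the second order of the time-convolutionless (TCL) expansion. From an approximate fourth order and a numerical extrapolation they concluded that, for the most favorable Gaussian disorder, the diffusive wavelengths span only a factor of about $7$, see also Ref.~\cite{sng}. Both findings rest on a truncated series.

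Rigorous results outside the localized regime concern weak disorder. They establish diffusion up to times that are a power of the inverse disorder \cite{esy,bdh}, or delocalization in volumes whose size is tied to the disorder \cite{yy}. At fixed weak uniform disorder, absolutely continuous spectrum has recently been reported \cite{oai3}. Building on this, Gao \cite{gao} has proposed a proof of diffusion for wave packets filtered into an energy interval near the band edge. Infinite temperature, however, involves all energies, including any mobility edge. The corresponding mean square displacement is the subject of Simon's third problem \cite{simon}, which is open. For Gaussian disorder we know of no bound valid at all times that improves on the ballistic $t^2$, unless the disorder is strong enough to localize all states.

Here we bound the dynamics without any expansion and without knowing which states are extended. We first show that, on large scales, transport can exceed diffusion by at most a subpolynomial factor. We then show for Cauchy disorder that the short diffusive range of Ref.~\cite{sg} disappears at a fixed accuracy, uniformly in the disorder.

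Our approach trades disorder for absorption, as in Lloyd's solution of the Cauchy model \cite{lloyd}. That this trade has a definite sign for transport is shown in the single-port comparison lemma of Ref.~\cite{oai2}, a work on localization in two dimensions. Related sign statements and interpolations appear in Refs.~\cite{gao,janis,sabot}. Ref.~\cite{oai2} also truncates the Cauchy law, and controls the error by a hierarchy of rare resonant cells. The new ingredients here are a flow that adds absorption on every site, with a cutoff growing as the absorption vanishes, and the weighted estimate (\ref{small}) that controls its error. Everything we use is derived below.

We adopt the geometry of Ref.~\cite{sg}, a periodic lattice of $N$ layers with $n \times n$ sites each ($N, n \geq 3$). The coordinate $x_1$ labels the layer. The hopping is $1$ within the layers and $\beta > 0$ between them. A density wave with wave number $q = 2\pi k/N$ relaxes on average according to
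\begin{equation}
F_q(t) = \E \sum_x \cos(q x_1) \, |\langle x | e^{-iHt} | 0 \rangle|^2 \; .
\end{equation}
We denote its Laplace transform by $\hat F_q(s)$ and put $W = 2(1-\cos q)\beta^2$. If $e^{-iHt}$ is expanded in powers of $T$, the $m$th term has range $m$ and norm at most $(\|T\|t)^m/m!$, whatever the potential. Hence $F_q$ and the resolvents below converge for $N, n \to \infty$, and bounds that are uniform in the size carry over to the infinite lattice.

Throughout, $c$ and $C$ are positive constants that depend only on $p$ and $\beta$. We assume that $p$ is twice continuously differentiable and that, for some $\alpha > 0$,
\begin{equation}
p(v) \geq c \, e^{-C|v|^\alpha} \, , \quad (1+v^2) \, p + |p'| + |p''| \leq C \; . \label{class}
\end{equation}
Gaussians of any variance have $\alpha = 2$. Student distributions, or $p \propto \exp[-(1+v^2)^{1/4}]$, admit $\alpha < 1$. With $L = \log(e+t)$ we set
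\begin{equation}
h(t) = \begin{cases} 1 \, , & \alpha < 1 \, , \\ L^C \, , & \alpha = 1 \, , \\ \exp(C L^{1-1/\alpha}) \, , & \alpha > 1 \, . \end{cases}
\end{equation}
We prove three statements.

i.) Under assumption (\ref{class}), for all $N$, $n$, $q$ and $t \geq 0$,
\begin{equation}
1 - F_q(t) \leq C \, W \, t \, h(t) \; . \label{res1}
\end{equation}
On the infinite lattice,
\begin{equation}
\E \sum_x |x|^2 \, |\langle x | e^{-iHt} | 0 \rangle|^2 \leq C \, t \, h(t) \; . \label{msd}
\end{equation}

ii.) For the Cauchy density $p(v) = \sigma/[\pi(v^2+\sigma^2)]$ the second order TCL rate is $\lambda = W/\sigma$, and for all $N$, $n$, $\beta$, $\sigma$, $q$ and $s > 0$
\begin{equation}
\hat F_q(s) \geq \Big[ s + \frac{2W}{s+2\sigma} \Big]^{-1} \geq \frac{1}{s+\lambda} \; . \label{res2}
\end{equation}

iii.) For Cauchy disorder on the infinite lattice with $\beta = 1$, every $\sigma > 0$ and every $0 < q \leq \pi$,
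\begin{equation}
\sup_{t \geq 0} \, [ \, F_q(t) - e^{-\lambda t} \, ] > 1/2000 \; . \label{res3}
\end{equation}

We begin by passing from the modes to the resolvent. By translation invariance,
\[
F_q(t) = \frac{1}{Nn^2} \, \E \, \Tr \{ e^{-iqx_1} e^{iHt} e^{iqx_1} e^{-iHt} \} \; .
\]
In the eigenbasis of $H$ this becomes $\int \cos(\omega t) \, \dd S_q(\omega)$ with a probability measure $S_q$. Its second moment is $\|[T,e^{iqx_1}]\|_{\rm HS}^2/(Nn^2) = 2W$. Since $1 - \cos u$ is bounded by both $u^2/2$ and $\frac52 u^2/(1+u^2)$, we have
\begin{align}
1 - F_q(t) &\leq W t^2 \; , \label{short} \\
1 - F_q(t) &\leq \tfrac52 \, [ \, 1 - s \hat F_q(s) \, ]_{s = 1/t} \; . \label{abel}
\end{align}
Let $G = (H-z)^{-1}$ with $z = E + i\eta$ and $s = 2\eta$. Plancherel's theorem gives
\begin{equation}
s \hat F_q(s) = \frac{\eta}{\pi} \int \dd E \; \Theta \, , \quad \Theta \equiv \sum_x \cos(qx_1) \, \E |G_{x0}|^2 \, . \label{planch}
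\end{equation}
For a real function $f$ on the lattice we define
\begin{align*}
K &= \eta^2 \sum_{x,y} (f_x - f_y)^2 \, |G_{xy}|^2 \; , \\
D &= \sum_x \sum_{y \sim x} (f_x - f_y)^2 \; .
\end{align*}
We are going to show that, for all $\eta$ below a constant $\eta_1$,
\begin{equation}
\int \dd E \; \E K \leq C \, h(1/\eta) \, D \; . \label{goal}
\end{equation}
This implies i.). Indeed, adding Eq.~(\ref{goal}) for $f = \cos(qx_1)$ and $f = \sin(qx_1)$ gives $1 - s\hat F_q(s) \leq C W h(1/\eta)/\eta$. Then Eq.~(\ref{res1}) follows from Eq.~(\ref{abel}) for large $t$ and from Eq.~(\ref{short}) for bounded $t$. Dividing by $q^2$, letting $q \to 0$ with Fatou's lemma, and treating the other two directions alike, we obtain Eq.~(\ref{msd}).

Next we describe how $K$ depends on a single site. The matrix $G$ is symmetric, so $A \equiv \im G = \eta G^\dagger G = \eta G G^\dagger$ is real and positive. Schur's formula gives
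\begin{equation}
G = G^{(x)} + G_{xx} \, \varphi \varphi^{\sf T} \, , \quad G_{xx} = \frac{1}{\epsilon_x - \zeta} \; , \label{schur}
\end{equation}
where $G^{(x)}$ is the resolvent with site $x$ deleted, $\varphi_x = 1$ and $\im \zeta \geq \eta$. None of $G^{(x)}$, $\varphi$, $\zeta$ depends on $\epsilon_x$. In particular, $\E \, \im G_{xx} \leq \pi \sup p$, which is Wegner's estimate \cite{wegner}.

Regard $f$ as a diagonal matrix. Then $B = [T,f]$ is real and antisymmetric, and $GBG = fG - Gf$. Therefore
\[
K = \Tr \{ Q A \} \, , \quad Q \equiv B^{\sf T} A B \geq 0 \; .
\]
With $\psi_x = G|x\rangle$ we introduce
\[
a_x = \psi_x^{\sf T} Q \psi_x \, , \quad Y_x = \psi_x^\dagger Q \psi_x = \eta \, \| (f - f_x) \psi_x \|^2 \; .
\]
Since $Q$ is real and positive, $|a_x| \leq Y_x$. Moreover, $\sum_x Y_x = K/\eta$. From $\partial_\eta G = i \sum_x \psi_x \psi_x^{\sf T}$ we get
\begin{equation}
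\partial_\eta K = 2 \sum_x \re a_x \; . \label{deta}
\end{equation}
A real shift $\epsilon_x \to \epsilon_x + u$ changes $G$ by $-\tau(u) \psi_x \psi_x^{\sf T}$, where $\tau(u) = u/(1 + uG_{xx})$. Write $\sqrt{\tau} \, \psi_x = b + i b'$ with real vectors $b$, $b'$. Then $A$ changes by $-(b b'^{\sf T} + b' b^{\sf T})$, and the antisymmetry of $B$ yields
\begin{equation}
K(\epsilon_x + u) - K(\epsilon_x) = -2 \, \im [\tau(u) a_x] - 2 (b^{\sf T} B b')^2 \, . \label{jump}
\end{equation}
The sign of the last term is the one found in Ref.~\cite{oai2}.

The effect of absorption in Eq.~(\ref{deta}) can be imitated by random real shifts of size at most $M$. Let $\chi(u) = (1+2u^2)\sqrt{1-u^2}$ and define the symmetric operator
\begin{multline*}
\mathcal{A}_M \Psi(v) = \int_0^M \dd u \, \frac{\chi(u/M)}{\pi u^2} \\ \times [ \, \Psi(v+u) + \Psi(v-u) - 2\Psi(v) \, ] \; .
\end{multline*}
We apply it to $K$ in the variable $\epsilon_x$. Dropping the square in Eq.~(\ref{jump}) and using $\tau(u)/u^2 = 1/u - 1/(u + 1/G_{xx})$, we find
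\begin{equation}
\mathcal{A}_M^{(x)} K \leq 2 \, \im [a_x \, m(w_x)] \, , \quad w_x \equiv \frac{-1}{M G_{xx}} \; . \label{gen}
\end{equation}
Here $\im w_x > 0$, and
\[
m(w) = \int_{-1}^1 \frac{\chi(u) \, \dd u}{\pi(u-w)} = -2w^3 + i (1+2w^2) \sqrt{1-w^2} \, .
\]
The weight $\chi$ is chosen such that $m$ has no linear term at $w = 0$. The explicit form for $|w| \leq 2$ and the integral for $|w| > 2$ show that
\begin{equation}
|m(w) - i| \leq C \min(1, |w|^2) \; . \label{mbound}
\end{equation}
If $m$ were equal to $i$, the right-hand side of Eq.~(\ref{gen}) would be the $x$th term of Eq.~(\ref{deta}). The imitation thus fails only where $G_{xx}$ is small.

The central step is to show that such sites carry little of the sum $\sum_x Y_x$. Let $|E| \leq E_0$, with a constant $E_0$ to be fixed later, and $\eta \leq 1$. For this step the $\epsilon_x$ may have any common density $\tilde p$ between $p/2$ and $3p/2$. We write $\E[\,\cdot\,;\,\cdot\,]$ for the average restricted to an event and put $Z = \E K/\eta + D$. We claim that for all $\delta > 0$
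\begin{align}
\sum_x \E \, |\epsilon_x - z|^2 \, Y_x &\leq C Z \; , \label{large} \\
\sum_x \E [ \, Y_x \, ; \, |G_{xx}| \leq \delta \, ] &\leq C \delta Z \; . \label{small}
\end{align}
To see this, let $Y_{xy} = \eta \|(f-f_x)\psi_y\|^2$. We have $Y_{xy} \leq 2Y_y + 2(f_x-f_y)^2 \, \im G_{yy}$, and so Wegner's estimate gives
\begin{equation}
\sum_x \sum_{y \sim x} \E Y_{xy} \leq C Z \; . \label{nbr}
\end{equation}
The columns of $G$ satisfy
\begin{equation}
(\epsilon_x - z) \, \psi_x + \sum_{y \sim x} T_{xy} \, \psi_y = |x\rangle \; . \label{column}
\end{equation}
Multiplication by $f - f_x$ annihilates the right-hand side. Together with Eq.~(\ref{nbr}) this proves Eq.~(\ref{large}).

For Eq.~(\ref{small}) we may assume $\delta < 1$. By Eq.~(\ref{large}), the event $|\epsilon_x - z| > 1/(2\delta)$ contributes at most $C\delta^2 Z$. Outside this event, the $x$th component of Eq.~(\ref{column}) shows that $|G_{xx}| \leq \delta$ forces $|G_{xy}| \geq c_0 \equiv 1/(8+4\beta)$ for some $y \sim x$. Fix such a pair, and fix all on-site energies except $v = \epsilon_y$. Let $\Omega$ be the set of $v$ for which $|G_{xx}| \leq \delta$ and $|G_{xy}| \geq c_0$.

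By Eq.~(\ref{schur}) at the site $y$, either $G_{xy}$ vanishes identically and $\Omega$ is empty, or $G_{xx}(v)$ runs once around a circle, with velocity $-G_{xy}(v)^2$. The part of a circle inside a disc of radius $\delta$ has length at most $2\pi\delta$. Hence
\begin{equation}
\int_\Omega \dd v \, |G_{xy}(v)|^2 \leq 2\pi\delta \; . \label{arc}
\end{equation}
For any other value $v'$ of $\epsilon_y$ the resolvent identity reads
\[
\psi_x(v) = \psi_x(v') - (v-v') \, G_{xy}(v) \, \psi_y(v') \; .
\]
For $v \in \Omega$ and $|v'| \leq 1$ it implies, because $|G_{xy}(v)| \geq c_0$,
\[
Y_x(v) \leq C (1+v^2) \, |G_{xy}(v)|^2 \, [ \, Y_x(v') + Y_{xy}(v') \, ] \; .
\]
We multiply by $\tilde p(v) \leq C/(1+v^2)$, integrate over $\Omega$ and use Eq.~(\ref{arc}). We then integrate over $v' \in [-1,1]$, where $\tilde p \geq c$. The result is
\[
\int_\Omega \dd v \, \tilde p \, Y_x \leq C\delta \int \dd v' \, \tilde p \, (Y_x + Y_{xy}) \; .
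\]
Averaging over the remaining sites and summing over $x$ and $y \sim x$ with Eq.~(\ref{nbr}) proves Eq.~(\ref{small}).

We use these estimates in the following form. For $M \geq 1$, Eq.~(\ref{large}) gives $\sum_x \E[Y_x ; |\epsilon_x| > M] \leq CZ/M^2$. Moreover, $\min(1,|w_x|^2)$ is the length of the set of $u \in (0,1)$ with $|G_{xx}| < 1/(M\sqrt u)$. Integrating Eq.~(\ref{small}) over $u$ therefore yields
\begin{equation}
\sum_x \E \, Y_x \big[ {\bf 1}_{|\epsilon_x| > M} + \min(1,|w_x|^2) \big] \leq \frac{CZ}{M} \; . \label{err}
\end{equation}

We now raise $\eta$ from a given $\eta_0$ to a constant $\eta_1$, and compensate by removing disorder. Let $M(\eta) = c_1 \log^{1/\alpha}(1/\eta)$. By assumption (\ref{class}) we can choose $c_1$ so small that $p \geq c\sqrt\eta$ on $[-3M,3M]$. We take $\eta_1 < 1$ small enough that $M(\eta_1) \geq 1$. Let $0 \leq \theta \leq 1$ be a smooth function that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $\eta_0 \leq \eta \leq \eta_1$ we define
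\[
g_\eta = \mathcal{A}_M [\, \theta(\cdot/M) \, p \,] \, , \quad p_\eta = p - \int_{\eta_0}^\eta \dd \eta' \, g_{\eta'} \; .
\]
The function $g_\eta$ has integral zero and vanishes outside $[-3M,3M]$. It is bounded by a constant, since $\theta(\cdot/M)p$ and its second derivative are. Thus $|g_\eta| \leq C\eta^{-1/2} p$, and
\begin{equation}
|p_\eta - p| \leq C \sqrt\eta \; p \; . \label{close}
\end{equation}
After decreasing $\eta_1$, independently of $\eta_0$, every $p_\eta$ is a probability density between $p/2$ and $3p/2$.

Let $\E_\eta$ be the average with density $p_\eta$ on every site, and $\bar K(\eta) = \E_\eta K(E+i\eta)$. For $\eta \geq \eta_0$, $K$ is a bounded function of finitely many variables with bounded derivatives, so we may differentiate. Equation~(\ref{deta}), the symmetry of $\mathcal{A}_M$ and Eq.~(\ref{gen}) give
\begin{align*}
\bar K' &= \sum_x \E_\eta \big[ \, 2 \, \re a_x - R_x \, \mathcal{A}_M^{(x)} K \, \big] \\
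&\geq 2 \sum_x \E_\eta \, \im \big\{ a_x \, [ \, i - R_x \, m(w_x) \, ] \big\} \; ,
\end{align*}
where $R_x = \theta(\epsilon_x/M) \, p(\epsilon_x)/p_\eta(\epsilon_x) \geq 0$. By Eqs.~(\ref{mbound}) and (\ref{close}),
\[
|i - R_x m(w_x)| \leq C \big[ \sqrt\eta + {\bf 1}_{|\epsilon_x| > M} + \min(1,|w_x|^2) \big] \, .
\]
With $|a_x| \leq Y_x$ and Eq.~(\ref{err}) we arrive at
\begin{equation}
\frac{\dd}{\dd \eta} (\bar K + \eta D) \geq - \frac{C}{\eta} \Big( \sqrt\eta + \frac{1}{M(\eta)} \Big) (\bar K + \eta D) \; . \label{flow}
\end{equation}
At the upper end, $\bar K(\eta_1) \leq \Tr\{B^{\sf T}B\}/\eta_1^2 \leq CD$. At the lower end, $p_{\eta_0} = p$. Integration of Eq.~(\ref{flow}) thus gives, for $|E| \leq E_0$,
\begin{equation}
\E K(E + i\eta_0) \leq C D \exp \int_{\eta_0}^{\eta_1} \frac{C \, \dd \eta}{\eta M(\eta)} \leq C \, h(1/\eta_0) \, D \, . \label{bulk}
\end{equation}

Large energies are handled by the fractional moments of Aizenman and Molchanov \cite{am}. For any complex $\zeta$ and $|E| \geq 2$,
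\begin{align*}
\int \dd v \, p(v) \, |v-\zeta|^{-2/3} &\leq C (1+|\zeta|)^{-2/3} \, , \\
\int \dd v \, p(v) \, \Big| \frac{v-z}{v-\zeta} \Big|^{2/3} &\geq c \, |E|^{2/3} (1+|\zeta|)^{-2/3} \, .
\end{align*}
For the first bound, split the integral at $|v-\zeta| = (1+|\zeta|)/4$ and note that $p \leq C(1+|\zeta|)^{-2}$ in the inner region. For the second, keep only $|v| \leq 1$. Put $\phi_{xy} = \E|G_{xy}|^{2/3}$. Equations (\ref{schur}) and (\ref{column}) at the site $y$ then yield
\[
\phi_{xy} \leq \nu \Big( \delta_{xy} + \sum_{y' \sim y} \phi_{xy'} \Big) \, , \quad \nu = C |E|^{-2/3} \; .
\]
We fix $E_0 \geq 2$ such that $\nu \leq 1/24$ for $|E| > E_0$. Summing over $y$ gives $\sum_y \phi_{xy} \leq 2\nu$. Next let $\Sigma = \sum_{x,y} (f_x-f_y)^2 \phi_{xy}$. From $(f_x-f_y)^2 \leq 2(f_x-f_{y'})^2 + 2(f_{y'}-f_y)^2$ we get $\Sigma \leq 12\nu\Sigma + 4\nu^2 D$, that is, $\Sigma \leq 8\nu^2 D$. Because $\eta|G_{xy}| \leq 1$ and $\eta \leq 1$,
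\[
\E K \leq \Sigma \leq C |E|^{-4/3} D \; .
\]
This is integrable over $|E| > E_0$. Together with Eq.~(\ref{bulk}) it proves Eq.~(\ref{goal}) and hence i.).

For Gaussian disorder of any strength, Eq.~(\ref{res1}) means that a long wave cannot lose half of its amplitude before a time
\[
c \, q^{-2} \exp \big( -C \sqrt{\log(1/q)} \, \big) \; .
\]
Thus the ballistic regime is always finite, and no superdiffusive power law takes its place. The dimension entered only through the number of neighbors, so i.) holds in every dimension.

The remaining question is at which wavelengths the decay actually is the exponential of Ref.~\cite{sg}. At fixed disorder, localized states in the spectral tails \cite{am} prevent the complete decay of long waves. Their weight vanishes with the disorder, however, so they do not decide whether tuning can help. For Cauchy disorder this can be decided.

In Ref.~\cite{sg} the second order rate is $W$ times the area under the correlation function $n^{-2} \Tr\{v_0(t) v_0\}$, $t \geq 0$. Here $v_0$ is the unit hopping between two adjacent layers, and it evolves with the layers decoupled. The layers are independent, and a Cauchy average multiplies the clean propagator of each by $e^{-\sigma t}$ \cite{lloyd}. The averaged correlation function is therefore $2e^{-2\sigma t}$, which gives $\lambda = W/\sigma$.

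For Cauchy disorder the trade needs no cutoff. The following inequality is a form of the comparison in Ref.~\cite{oai2}, and we derive it directly. Equation~(\ref{schur}) remains valid if other sites carry energies in the lower half plane. Let $\E_x$ be the average over $\epsilon_x$, and let $G'$ be the resolvent with $\epsilon_x = -i\sigma$. The residue theorem gives $\E_x G = G'$. Since $|G_{xx}|^2 = \im G_{xx}/\im\zeta$ and $\im G'_{xx} = (\sigma + \im\zeta)|G'_{xx}|^2$, the variance of $G_{xx}$ is $\sigma|G'_{xx}|^2/\im\zeta$.

For a real function $d$ put $I(G,d) = \sum_{y,y'} d_y d_{y'} |G_{yy'}|^2$ and $\Delta = \sum_y d_y |\varphi_y|^2$. Let $d'$ arise from $d$ by adding $\sigma\mu_x$ at the site $x$, with $\mu_x$ real. Then
\begin{gather*}
\E_x I(G,d) = I(G',d) + \sigma |G'_{xx}|^2 \, \Delta^2/\im\zeta \; , \\
I(G',d') - \sigma\mu_x^2 \, \im G'_{xx} \hspace{8em} \\
\hspace{3em} = I(G',d) + \sigma |G'_{xx}|^2 (2\mu_x\Delta - \mu_x^2 \, \im\zeta) \; .
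\end{gather*}
Completing the square shows that the first quantity is at least the second. We apply this to all sites in turn, starting from $d = \eta f$ and choosing $\mu_x = \mu f_x$. In the end $G$ is replaced by $G^0 = (T - E - i\eta')^{-1}$, where $\eta' = \eta + \sigma$. The later averages turn each $\im G'_{xx}$ into $\rho \equiv \im G^0_{00}$. Adding the results for $f = \cos(qx_1)$ and $f = \sin(qx_1)$, we find for every real $\mu$
\[
\eta^2 \Theta \geq (\eta + \sigma\mu)^2 \, \Theta^0 - \sigma\mu^2 \rho \; ,
\]
where $\Theta^0$ is formed with $G^0$ as in Eq.~(\ref{planch}). Since $\Theta^0 \leq \rho/\eta' < \rho/\sigma$, we may maximize over $\mu$ and obtain
\begin{equation}
\Theta \geq \frac{\Theta^0}{1 - \sigma\Theta^0/\rho} \; . \label{ladder}
\end{equation}
The right-hand side is the familiar sum of ladder diagrams.

Let $\langle \cdot \rangle$ denote the average over $E$ with the normalized weight $\rho/\pi$. Put $r = \eta/\sigma$ and $U(E) = 1 - \eta'\Theta^0/\rho \geq 0$. Equations (\ref{planch}) and (\ref{ladder}) give
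\begin{equation}
s \hat F_q(s) \geq r(1+r) \, \Big\langle \frac{1}{r+U} \Big\rangle - r \; . \label{mix}
\end{equation}
Applying Eq.~(\ref{planch}) to the clean lattice, whose measure $S_q^0$ also has second moment $2W$, we get by concavity in $\omega^2$
\begin{equation}
\langle U \rangle = \int \frac{\omega^2 \, \dd S^0_q}{\omega^2 + 4\eta'^2} \leq \frac{2W}{2W + 4\eta'^2} \; . \label{mean}
\end{equation}
By Jensen's inequality we may replace $U$ in Eq.~(\ref{mix}) by this upper bound. The result is Eq.~(\ref{res2}).

To prove iii.) we keep the gap in Jensen's inequality, which measures the energy dependence of the relaxation rate. Let $\beta = 1$ and choose $s = \lambda$, so that $r = W/(2\sigma^2)$. If $r \geq 1/500$, the short time bound (\ref{short}) suffices. It gives
\[
F_q(t) - e^{-\lambda t} \geq \lambda t - (W + \lambda^2/2) \, t^2 \; ,
\]
and the maximum of the right-hand side is $r/(2+2r) \geq 1/1002$.

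Now let $r < 1/500$. The supremum in Eq.~(\ref{res3}) is at least its average with the weight $se^{-st}$, which is $s\hat F_q(s) - 1/2$. Put $X = r + U$, and let $\mathcal{C}$ be the covariance of $U$ and $\cos(\xi E)$ for some $\xi > 0$. The Cauchy--Schwarz inequality gives
\[
\Big\langle \frac1X \Big\rangle - \frac{1}{\langle X \rangle} = \frac{\langle (X - \langle X \rangle)^2/X \rangle}{\langle X \rangle^2} \geq \frac{\mathcal{C}^2}{\langle X \rangle^3} \; .
\]
By Eq.~(\ref{mean}), $\langle U \rangle \leq r' \equiv W/(2\eta'^2) = r/(1+r)^2$, and hence $\langle X \rangle \leq 2r$. With $U$ replaced by $\langle U \rangle$, the right-hand side of Eq.~(\ref{mix}) is at least $1/2$, as in Eq.~(\ref{res2}). Therefore
\begin{equation}
s \hat F_q(s) - 1/2 \geq \mathcal{C}^2/(8r^2) \; . \label{gap}
\end{equation}

The covariance refers to the clean lattice and can be calculated. Let $\omega = 2\sqrt W \sin k_1$ and
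\[
e_\pm = 2\cos\tfrac q2 \cos k_1 + 2\cos k_2 + 2\cos k_3 \pm \omega/2
\]
be the band energies at two momenta that differ by $q$. Then
\[
\rho \, U = \frac{\eta'}{2} \int \frac{\dd^3 k}{(2\pi)^3} \, \frac{\omega^2}{|e_+ - E - i\eta'|^2 \, |e_- - E - i\eta'|^2} \; .
\]
Write $\ell = \eta'\xi$ and $J_j = J_j(2\xi)$ for the Bessel functions. Integration over $E$ by residues gives $\langle \cos \xi E \rangle = e^{-\ell} J_0^3$ and
\begin{multline*}
\langle U \cos \xi E \rangle = e^{-\ell} J_0^2 \int_{-\pi}^{\pi} \frac{\dd k_1}{2\pi} \, \frac{\omega^2}{\omega^2 + 4\eta'^2} \\
\times \cos \big( 2\xi \cos\tfrac q2 \cos k_1 \big) \Big[ \cos\frac{\omega\xi}{2} + \frac{2\eta'}{\omega} \sin\frac{\omega\xi}{2} \Big] \, .
\end{multline*}
We choose $2\xi = \min(1, 1/\eta')$, so that $\ell \leq 1/2$. Since $\omega^2 \leq 8r\eta'^2$, the three factors in the integrand are at least $(1-2r)\,\omega^2/(4\eta'^2)$, $\cos(2\xi\cos k_1) > 0$ and $(1-r)(1+\ell)$, respectively. The mean of $\sin^2 k_1 \cos(2\xi\cos k_1)$ is $(J_0+J_2)/2$. Using $1 - 3r \geq 0.994$ and $\langle U \rangle \leq r'$, we obtain
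\[
\mathcal{C} \geq r' e^{-\ell} J_0^2 \, [ \, 0.994 \, (1+\ell)(J_0+J_2) - J_0 \, ] \; .
\]
If $\eta' \leq 1$, then $2\xi = 1$, $0.7651 < J_0 < 0.7652$ and $J_2 > 0.1149$. The bracket is at least $0.1096\,(1+2\ell) \geq 0.1096\,e^\ell$, so $\mathcal{C} \geq 0.064\,r'$. If $\eta' > 1$, then $\ell = 1/2$, $J_0 > 0.765$ and $J_2 \geq 0$, so $\mathcal{C} \geq 0.13\,r'$. In both cases Eq.~(\ref{gap}) yields
\[
s \hat F_q(s) - \frac12 \geq \frac{0.064^2}{8 \, (1.002)^4} > \frac{1}{2000} \; ,
\]
which proves iii.).

Hence, for Cauchy disorder, no choice of $\sigma$ and no wavelength brings a mode within $1/2000$ of the second order exponential, or of any faster one. This constant is not optimized, and it does not exclude a diffusive range at a coarser accuracy. We have not proved the analogue of iii.) for Gaussian disorder, where our result is i.). There the factor $h$ remains, although we expect that it can be removed. Bounded distributions such as the uniform one are not covered by assumption (\ref{class}). Finally, all our bounds limit the speed of transport from above. For $\alpha < 1$ they give the upper half of the linear law asked for by Simon, on disorder average and with all energies included. The matching lower bound is not addressed here.

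\end{document}
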